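\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}
\newcommand{\AdS}{\mathrm{AdS}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\vol}{\mathrm{vol}}

\title[A Zariski dense closed anti-de Sitter manifold]{A Zariski dense closed anti-de Sitter manifold of dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Zeghib conjectured that every closed anti-de Sitter manifold of dimension $2n+1\geq 5$ is standard, meaning that its holonomy lies virtually in $\U(n,1)$. We disprove this. We construct a closed anti-de Sitter $5$-manifold whose holonomy is Zariski dense in $\SO_0(4,2)$. It is a circle bundle over an explicit complex projective surface, and it is not a deformation of a standard manifold.

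Zariski density comes from a criterion that holds in every dimension $2n+1\geq5$. The holonomy $\Gamma$ is Zariski dense exactly when its critical exponent is smaller than the standard value, or equivalently when the matrix coefficients of $L^2(G/\Gamma)$ decay faster than in the standard case.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation and statement of the main theorem}
Anti-de Sitter space is the quadric
\[
\AdS^{m+1}=\{x\in\mathbb R^{m,2}:\langle x,x\rangle=-1\},
\]
a Lorentzian manifold of constant curvature $-1$. It has compact quotients only when $m=2n$ is even. Put $G=\SO_0(2n,2)$. We call a discrete subgroup $\Gamma<G$ a \emph{uniformizing group} if it acts properly discontinuously and cocompactly on $\AdS^{2n+1}$. The basic examples come from complex hyperbolic geometry.

\begin{thm}[Kulkarni \cite{Ku}]
Every cocompact lattice of $\U(n,1)<G$ is a uniformizing group.
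\end{thm}

A uniformizing group is \emph{standard} if some finite index subgroup is conjugate into $\U(n,1)$. For $n=1$ there are many non-standard groups \cite{Go,Sa}. In higher dimensions the expectation has been the opposite.

\begin{conj}[Zeghib \cite{Ze}; see also \cite{BBD}]\label{conj}
For $n\geq2$, every uniformizing group is standard. In particular, none is Zariski dense in $G$.
\end{conj}

Much has been learned about compact quotients since then. For the companion space $G/\U(n,1)$, Kassel \cite{Ka} found Zariski dense deformations of standard quotients, and there are exotic quotients which are not such deformations \cite{LM,MST}. Kassel--Tholozan \cite{KT} proved that uniformizing groups are Anosov. Kassel--Morita--Tholozan \cite{KMT} excluded compact quotients in many other signatures. For $\AdS^{2n+1}$ with $n\geq 2$, however, all previous examples that we know of are standard. Our main result is the following.

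\begin{thm}[Theorem \ref{main2}]\label{main}
There are a smooth complex projective surface $Y$ and a faithful representation $\pi_1(Y)\to\SO_0(4,2)$ whose image $\Gamma$ has the following properties.
\begin{itemize}
\item[(a)] $\Gamma$ acts freely, properly discontinuously and cocompactly on $\AdS^5$, and the quotient is a circle bundle over $Y$.
\item[(b)] No finite index subgroup of $\Gamma$ is isomorphic to a cocompact lattice of $\U(2,1)$.
\item[(c)] $\Gamma$ is Zariski dense in $\SO_0(4,2)$.
\end{itemize}
In particular, Conjecture \ref{conj} is false.
\end{thm}

Our approach to Zariski density is modelled on that of Skenderi \cite{Sk}. He places a subgroup that is not Zariski dense in a reductive or a parabolic subgroup and bounds its growth there. Through the work of Benoist--Liang \cite{BL}, he relates this growth to the quasi-regular representation.

For $g\in G$, let $e^{t_1(g)}\geq e^{t_2(g)}\geq1$ be the two largest singular values. Let $\delta(\Gamma)$ be the abscissa of convergence of
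\[
\sum_{\gamma\in\Gamma}e^{-s(t_1(\gamma)+t_2(\gamma))},
\]
and let $\theta_{G/\Gamma}$ be the coefficient decay exponent of $L^2(G/\Gamma)$, recalled in section \ref{sec:BL}.

\begin{thm}\label{criterion}
Let $n\geq2$ and let $\Gamma<G$ be a uniformizing group. Then $\delta(\Gamma)\leq n$ and $\theta_{G/\Gamma}\leq \frac{n}{2n-1}$, and the following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ is not standard;
\item[(ii)] $\Gamma$ is Zariski dense in $G$;
\item[(iii)] $\delta(\Gamma)<n$;
\item[(iv)] $\theta_{G/\Gamma}<\frac n{2n-1}$.
\end{itemize}
\end{thm}

\begin{rem}
The equivalence of (i) and (ii) goes back to Zeghib \cite{Ze}; we give a proof by counting. The inequality in (iii) runs opposite to the one in \cite{Sk}: among uniformizing groups, the Zariski dense ones grow more slowly.
\end{rem}

\begin{rem}
Our construction is special to dimension five. We do not decide whether non-standard uniformizing groups exist for $n\geq3$.
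\end{rem}

\subsection{Brief sketch of the proof}
Comparing the volume of a large ball in $\AdS^{2n+1}$ with the translates of a compact set determines a weighted orbit count for $\Gamma$. A group that preserves a proper totally geodesic subspace cannot reach this count. The count also shows that $\delta(\Gamma)=n$ forces $t_1-t_2$ to be bounded. This proves Theorem \ref{criterion}.

The criterion suggests where to look for an example. The group $\SO_0(4,2)$ is covered by $\SU(2,2)$, and (iii) then implies $\sum\|\gamma\|^{-4}<\infty$ for the norm on $\mathbb C^4$. Since $K_{\mathbb P^3}=\mathcal O(-4)$, one expects the limit set in $\mathbb P^3$ to annihilate $(3,0)$-forms, and so to bound a complex surface. This is only motivation, and the proofs do not use it.

We build such a surface from a variation of Hodge structure with Hodge numbers $(1,2,1)$, obtained from Simpson's theorem. A maximum principle bounds its second fundamental form. That bound makes a tautological map from a circle bundle to $\AdS^5$ a local diffeomorphism.

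Several ingredients have precedents. The surface $Y$ is a branched cover of the kind studied by Hirzebruch \cite{Hi} and Zheng \cite{Zh}. Its choice was guided by Appell's system $F_4$, by the work of Sasaki--Yoshida \cite{SY} on systems of rank four, and by Uluda\u g's orbifolds \cite{Ul}. The maximum principle is of the type found in \cite{Is,CTT,Fi}. Alessandrini--Li \cite{AL} used Higgs bundles to put anti-de Sitter structures on circle bundles in dimension three.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects facts on $G$ and its discrete subgroups, and section \ref{sec:simpson} states what we need from Simpson's work. We prove Theorem \ref{criterion} in section \ref{sec:growth} and Theorem \ref{main} in section \ref{sec:main}.

\section{The group $\SO_0(2n,2)$ and its discrete subgroups}\label{sec:prelim}
Throughout, $n\geq2$. We write $A\ll B$ if $A$ is at most a constant multiple of $B$, and $A\asymp B$ if $A\ll B\ll A$.

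\subsection{Basic structure}
Write the quadratic form on $\mathbb R^{m,2}$ as $|z|^2-2x_1y_1-2x_2y_2$, and let $|\cdot|$ be the Euclidean norm in these coordinates. Up to multiplication on both sides by the maximal compact subgroup, each $g\in \mathrm O(m,2)$ multiplies $x_i$ by $e^{t_i}$ and $y_i$ by $e^{-t_i}$. The pair $(t_1,t_2)$ is its Cartan projection. Put
\[
\tau=t_1+t_2=\log\|\Lambda^2g\|,\qquad \sigma=t_1-t_2 .
\]
For $G$, the sum of the positive roots with multiplicity is
\[
2\rho=2nt_1+(2n-2)t_2=(2n-1)\tau+\sigma .
\]
The function $\sigma$ is bounded on every conjugate of $\U(n,1)$. It is unbounded on every Zariski dense subgroup, because the limit cone of such a subgroup has non-empty interior \cite{Be}.

\begin{fact}[Di Scala--Leistner \cite{DL}]\label{DL}
A proper connected Lie subgroup of $G$ that acts irreducibly on $\mathbb R^{2n,2}$ is conjugate in $\mathrm O(2n,2)$ to a subgroup of $\U(n,1)$.
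\end{fact}

\subsection{Growth and the quasi-regular representation}\label{sec:BL}
The exponent $\theta_{G/\Gamma}$ is the infimum of the $\theta\in[0,1]$ for which the matrix coefficient of every $f\in C_c(G/\Gamma)$ is $O_f(e^{2(\theta-1)\rho(t_1,t_2)})$. Let $\psi_\Gamma$ be Quint's growth indicator function. Benoist--Liang \cite[Theorem A and Proposition 4.17]{BL} proved that
\[
\theta_{G/\Gamma}=\max\{0,\ \sup \psi_\Gamma/2\rho\},
\]
where the supremum is over the positive Weyl chamber.

We always have $\psi_\Gamma\leq\delta(\Gamma)\tau$. If $\Gamma$ is infinite and $\sigma$ is bounded on $\Gamma$, then equality holds on the ray $t_1=t_2$. Hence
\begin{equation}\label{theta}
\theta_{G/\Gamma}\leq\frac{\delta(\Gamma)}{2n-1},\quad\text{with equality if $\sigma$ is bounded on $\Gamma$.}
\end{equation}

\subsection{Anosov subgroups}
A representation of a finitely generated group in $G$ is called \emph{Anosov} here if $t_2(\gamma)$ grows at least linearly in the word length $|\gamma|$.

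\begin{fact}[Kassel--Tholozan {\cite[Theorem 1.11]{KT}}]\label{KT}
A discrete subgroup of $G$ is uniformizing if and only if it is Anosov and word hyperbolic, with boundary of covering dimension $2n-1$.
\end{fact}

The Anosov property depends only on the semisimplification of a representation \cite{GGKW}. So if a uniformizing group lies in a parabolic subgroup, its projection to a Levi factor is again uniformizing.

For an Anosov subgroup, $\tau(ab)=\tau(a)+\tau(b)+O(1)$ whenever $|ab|=|a|+|b|$ \cite{BPS}. Thus $\tau(a^{-1}b)$ is a left-invariant hyperbolic pseudo-metric on $\Gamma$, quasi-isometric to the word metric (see also \cite{DK}). The following are standard properties of such metrics; for (b), see \cite{Co,BHM}.

\begin{fact}\label{hyp}
Let $\Gamma$ be uniformizing. There are $c>0$ and a finite set $F\subset\Gamma$ with the following properties.
\begin{itemize}
\item[(a)] For all $a,b\in\Gamma$, some $f\in F$ satisfies $\tau(afb)\geq\tau(a)+\tau(b)-c$.
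\item[(b)] The sets $A_r=\{\gamma: r\leq\tau(\gamma)<r+c\}$ satisfy $\#A_r\asymp e^{\delta(\Gamma)r}$ for $r\geq0$.
\item[(c)] If $\tau(x)+\tau(x^{-1}w)\leq\tau(w)+r$ holds for both $x=a$ and $x=a'$, then $\tau(a^{-1}a')\leq|\tau(a')-\tau(a)|+r+c$.
\end{itemize}
\end{fact}

\section{Background on the work of Simpson}\label{sec:simpson}
Let $Y$ be a smooth projective surface with an ample class. A \emph{system of Hodge bundles} is a holomorphic bundle $E=\bigoplus E_p$ with a holomorphic $1$-form $\phi$ valued in $\mathrm{End}(E)$, such that $\phi_v(E_p)\subset E_{p+1}$ and $\phi_v\phi_w=\phi_w\phi_v$ for all tangent vectors $v,w$. If $c_1(E)=0$, it is \emph{stable} when every $\phi$-invariant subsheaf of rank strictly between $0$ and $\operatorname{rk}E$ has negative degree.

\begin{thm}[Simpson {\cite[Theorem 1 and \S8]{Si}}]\label{simpson}
Let $(E,\phi)$ be a stable system of Hodge bundles with $\det E$ trivial and $\mathrm{ch}_2(E)=0$. Then $E$ has a Hermitian metric making the $E_p$ orthogonal, whose Chern connection $\nabla$ is such that $D=\nabla+\phi+\phi^*$ is flat. The connection $D$ preserves a complex volume form. It also preserves the Hermitian form obtained by giving the metric alternating signs on the $E_p$.
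\end{thm}

Flatness of $D$ implies that the curvature of $\nabla$ is
\begin{equation}\label{hitchin}
R_{v\bar v}=\phi_v^*\phi_v-\phi_v\phi_v^* .
\end{equation}

We also need the following consequence of the Aubin--Yau theorem and the Kobayashi--L\"ubke theorem \cite{Ko}.

\begin{fact}\label{semistable}
If $K_Y$ is ample, then $T_Y$ is semistable with respect to $K_Y$.
\end{fact}

\section{Zariski density via critical exponents}\label{sec:growth}
For a discrete subgroup $\Gamma<\mathrm O(m,2)$ with $m\geq2$, put
\[
V_\Gamma(R)=\sum_{\gamma\in\Gamma,\ t_2(\gamma)\leq R}\min\{1,e^{R-t_1(\gamma)}\}.
\]

\begin{lem}\label{volume}
If $\Gamma$ acts properly on $\AdS^{m+1}$, then $V_\Gamma(R)\ll e^{mR}$ for $R\geq0$. If the action is also cocompact, then $V_\Gamma(R)\gg e^{mR}$ for large $R$.
\end{lem}
\begin{proof}
The set $B_R=\{x\in\AdS^{m+1}:|x|\leq e^R\}$ has volume $\asymp e^{mR}$ for $R\geq1$. Fix $B=B_r$ with $r\geq1$. In the cocompact case, take $r$ so large that the translates of $B$ cover.

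To estimate $\vol(gB\cap B_R)$, we may take $g$ diagonal. For $x\in B$,
\[
\max\{e^{t_1}|x_1|,e^{t_2}|x_2|\}\leq|gx|\ll1+e^{t_1}|x_1|+e^{t_2}|x_2| .
\]
On the quadric, $(x_1,x_2)$ never vanishes, and $x_1$ is a submersion that vanishes at an interior point of $B$. Hence there is $c_0$ such that, for $R\geq c_0$:
\begin{itemize}
\item $gB\cap B_R$ is empty if $t_2>R+c_0$;
\item $\vol(gB\cap B_R)\ll\min\{1,e^{R-t_1}\}$ for all $g$;
\item $\vol(gB\cap B_R)\gg\min\{1,e^{R-t_1}\}$ if $t_2\leq R-c_0$.
\end{itemize}
By properness, the sets $\gamma B$ overlap with bounded multiplicity. Summing over $\gamma$ gives the upper bound. In the cocompact case they cover $B_R$, which gives the lower bound.
\end{proof}

\begin{cor}\label{tail}
If $\Gamma<G$ is uniformizing, then for all $R,j\geq0$,
\[
\#\{\gamma\in\Gamma:\tau(\gamma)\leq R,\ \sigma(\gamma)\geq j\}\ll e^{nR-(n-1)j}.
\]
In particular, $\delta(\Gamma)\leq n$.
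\end{cor}
\begin{proof}
An element with $\tau\leq R$ and $i\leq\sigma<i+1$ contributes at least $e^{-i-1}$ to $V_\Gamma((R-i)/2)$. So there are $\ll e^{n(R-i)+i}$ such elements. Sum over $i=j,j+1,\dots$.
\end{proof}

The next proof follows the division into reductive and parabolic cases used in \cite{Sk}.

\begin{prop}\label{dichotomy}
A uniformizing group which is not Zariski dense is standard.
\end{prop}
\begin{proof}
We first show that every uniformizing group $\Gamma$ acts irreducibly on $\mathbb R^{2n,2}$. Suppose that it preserves a proper non-zero subspace $U$.

\textbf{Case 1:} $U$ is non-degenerate. Replacing $U$ by $U^\perp$ if necessary, we may assume that it has signature $(k,2)$ or $(k,1)$. Then $\Gamma$ acts properly on $U\cap\AdS^{2n+1}$. After conjugating, we may assume that $U$ and $U^\perp$ are also orthogonal for the Euclidean norm.

Suppose the signature is $(k,2)$, so that $k<2n$. Restriction to $U$ has finite kernel and does not change $t_1$ or $t_2$. By Fact \ref{KT}, $t_2$ is unbounded, so $k\geq2$. Lemma \ref{volume} now gives $V_\Gamma(R)\ll e^{kR}$.

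Suppose the signature is $(k,1)$. Then $\Gamma$ acts properly on the real hyperbolic spaces of $U$ and of $U^\perp$, and $t_2(\gamma)$ is the smaller of its two displacements. Both spaces have dimension at most $2n$, so $V_\Gamma(R)\ll e^{(2n-1)R}$.

Either bound contradicts $V_\Gamma(R)\gg e^{2nR}$.

\textbf{Case 2:} $U$ is degenerate. Then $\Gamma$ lies in the parabolic subgroup stabilizing the isotropic subspace $U\cap U^\perp$. Its projection to a Levi factor is uniformizing, and it preserves a non-degenerate subspace of dimension $2$ or $4$. Since $2n+2>4$, this contradicts Case 1.

Finally, let $H$ be the identity component of the Zariski closure of $\Gamma$. The group $\Gamma\cap H$ has finite index in $\Gamma$, so it is uniformizing. Hence $H$ acts irreducibly, and Fact \ref{DL} applies.
\end{proof}

\begin{prop}\label{rigid}
If $\Gamma$ is uniformizing and $\delta(\Gamma)=n$, then $\sigma$ is bounded on $\Gamma$.
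\end{prop}
\begin{proof}
We start with an inequality from linear algebra. If $w=g_1g_2g_3$ and $\tau(w)\geq\sum\tau(g_i)-r$, then
\begin{equation}\label{distortion}
\sigma(g_2)\leq\sigma(w)+\sigma(g_1)+\sigma(g_3)+r .
\end{equation}
To see this, let $\Pi$ be a plane whose area $w$ expands by $e^{\tau(w)}$. Restrict $g_3,g_2,g_1$ to $\Pi$, $g_3\Pi$, $g_2g_3\Pi$ respectively. The two logarithmic singular values of the restriction of $g_i$ are at most $t_1(g_i)$ and $t_2(g_i)$, and the six deficits sum to at most $r$. For isomorphisms between Euclidean planes, the difference of the logarithmic singular values is subadditive and invariant under inversion. This gives \eqref{distortion}.

By Fact \ref{hyp}(b) and Corollary \ref{tail}, there is $j$ such that at least half of every $A_r$ satisfies $\sigma\leq j$. Call such elements \emph{good}. Fix $g\in\Gamma$, put $s=\tau(g)$, and let $R$ be large. Implied constants below do not depend on $g$ or $R$ unless indicated.

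A \emph{marking} of $w\in\Gamma$ is a factorization $w=afgf'b$ with $a,b$ good and $f,f'\in F$, such that
\[
R\leq\tau(a)+s+\tau(b)\leq R+2c,\qquad \tau(w)\geq\tau(a)+s+\tau(b)-2c .
\]
Let $X(w)$ be the number of markings of $w$. If $X(w)>0$, then $\tau(w)=R+O(1)$, and \eqref{distortion} gives $\sigma(w)\geq\sigma(g)-O(1)$.

For each multiple $r$ of $c$ in $[0,R-s]$, choose good elements $a\in A_r$ and $b\in A_{R-s-r}$. Applying Fact \ref{hyp}(a) twice completes each such pair to a marking. Hence
\[
\sum_wX(w)\gg(R-s)e^{n(R-s)} .
\]

Now take two markings $w=a_1f_1gf_1'b_1=a_2f_2gf_2'b_2$ with $\tau(a_1)\leq\tau(a_2)$. Fact \ref{hyp}(c) applies to $a_1$, $a_1f_1g$ and $a_2$ with $r=O(1)$.

If $\tau(a_2)\geq\tau(a_1f_1g)$, then $d=(a_1f_1g)^{-1}a_2$ satisfies
\[
\tau(a_1)+\tau(d)+\tau(b_2)\leq R-2s+O(1).
\]
The pair of markings is determined by $a_1,d,b_2$ and four elements of $F$. So there are $\ll R^2e^{n(R-2s)}$ such pairs.

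Otherwise $\tau(a_1^{-1}a_2)\leq s+O(1)$. The first marking then determines the second up to $O_g(1)$ choices, so there are $O_g(Re^{nR})$ such pairs.

For $R$ large in terms of $g$, it follows that $\sum X(w)^2\ll R^2e^{n(R-2s)}$. By Cauchy--Schwarz, $\gg e^{nR}$ elements have a marking. By Corollary \ref{tail}, the number of such elements is $\ll e^{nR-(n-1)\sigma(g)}$. Since $n\geq2$, we get $\sigma(g)=O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
The two inequalities follow from Corollary \ref{tail} and \eqref{theta}. Proposition \ref{dichotomy} gives (i)$\Rightarrow$(ii). If $\Gamma$ is Zariski dense, then $\sigma$ is unbounded, so Proposition \ref{rigid} gives (ii)$\Rightarrow$(iii). The implication (iii)$\Rightarrow$(iv) follows from \eqref{theta}.

If $\Gamma$ is standard, then $\sigma$ is bounded, so the lower bound in Lemma \ref{volume} gives $\delta(\Gamma)=n$. Then $\theta_{G/\Gamma}=\frac n{2n-1}$ by \eqref{theta}. This proves (iv)$\Rightarrow$(i).
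\end{proof}

\section{Establishing the main theorem}\label{sec:main}
\subsection{The surface}
Let $C=\{x^8+y^8=z^8\}\subset\mathbb P^2$. This curve has genus $21$, and $K_C=\mathcal O_C(5)$, where $\mathcal O_C(1)$ has degree $8$. The function $u=(x/z)^8$ is a Galois cover $C\to\mathbb P^1$ of degree $64$. It is branched over $0,1,\infty$, and each of these has eight preimages, all of ramification index $8$.

Let $S=C\times C$, let $h=\mathcal O_C(1)\boxtimes\mathcal O_C(1)$, and let
\[
Z=\{(p,p')\in S:u(p)=u(p')\}.
\]
Then $Z\sim8h$, and $Z$ is the union of the graphs of the $64$ deck transformations. It is smooth except at the $3\cdot8\cdot8=192$ points where $u(p)=u(p')\in\{0,1,\infty\}$. Near these it has the equation $s^8=t^8$.

Let $\widetilde S$ be the blow-up of these points, and let $\mathcal E$ be the total exceptional divisor. The strict transform $\widetilde Z\sim8h-8\mathcal E$ is a disjoint union of $64$ copies of $C$. Each copy meets $\mathcal E$ in $24$ points.

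Define $Y$ to be the double cover of $\widetilde S$ branched along $\widetilde Z$, associated with the line bundle $4h-4\mathcal E$. It is a smooth connected projective surface. We keep the notation $h,\mathcal E$ for the pullbacks to $Y$, and write $K=K_Y$ and $T=T_Y$.

\begin{lem}\label{numbers}
On $Y$ we have $h^2=256$, $\mathcal E^2=-384$ and $h\cdot\mathcal E=0$. Moreover
\[
K=9h-3\mathcal E,\qquad K^2=17280,\qquad c_2(Y)=6144,
\]
and $K$ is ample.
\end{lem}
\begin{proof}
On $\widetilde S$ we have $h^2=128$ and $\mathcal E^2=-192$, and these numbers double on $Y$. The ramification formula gives $K=(5h+\mathcal E)+(4h-4\mathcal E)$, and hence the value of $K^2$. Also
\[
c_2(Y)=2\chi(\widetilde S)-\chi(\widetilde Z)=2(1600+192)+64\cdot40=6144 .
\]

On $\widetilde S$, the class $9h-3\mathcal E$ is numerically $6h+\frac38\widetilde Z$. It has degree $3$ on each exceptional curve and degree $9\cdot16-3\cdot24=72$ on each component of $\widetilde Z$. On any other curve, $h$ is positive and $\widetilde Z$ is non-negative. Its square is positive, so it is ample by the Nakai--Moishezon criterion. Hence so is its pullback $K$.
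\end{proof}

\subsection{The flat bundle}
The cotangent bundle of $S$ is a sum of two line bundles, whose product $K_S=5h$ is a summand of $\mathrm{Sym}^2\Omega_S$. This gives a nowhere vanishing section of $\mathrm{Sym}^2\Omega_S\otimes K_S^{-1}$. Pull it back to $Y$ and multiply by the canonical section of $\mathcal O(\mathcal E)$. We obtain
\[
q\in H^0(Y,\mathrm{Sym}^2\Omega_Y\otimes\mathcal A),\qquad\mathcal A=-5h+\mathcal E .
\]
The section $q$ is not identically zero, and it vanishes along $\mathcal E$.

Choose a line bundle $\mathcal M$ on $C$ with $\mathcal M^4\cong\mathcal O_C(14)$. This is possible because $4$ divides the degree $112$ and the Jacobian is divisible. On $Y$, put
\[
L=(\mathcal M\boxtimes\mathcal M)(-\mathcal E),\qquad P=L\otimes T,\qquad N=L\otimes\mathcal A,\qquad E=L\oplus P\oplus N .
\]
For $v\in T$, define
\[
\phi_v(\ell)=\ell\otimes v,\qquad \phi_v(\ell\otimes w)=\ell\otimes q(v,w),\qquad \phi_v(N)=0 .
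\]
Since $q$ is symmetric, $(E,\phi)$ is a system of Hodge bundles.

\begin{prop}\label{stable}
The bundle $\det E$ is trivial, $\mathrm{ch}_2(E)=0$, and $(E,\phi)$ is stable with respect to $K$.
\end{prop}
\begin{proof}
First,
\[
\det E=4L-K+\mathcal A=(14h-4\mathcal E)-(9h-3\mathcal E)+(-5h+\mathcal E)=0 .
\]
Numerically $L=\frac72h-\mathcal E$ and $N=-\frac32h$. By Lemma \ref{numbers},
\[
L^2=2752,\qquad L\cdot K=6912,\qquad N^2=576,\qquad N\cdot K=-3456 .
\]
Therefore
\begin{align*}
\mathrm{ch}_2(E)&=\tfrac12L^2+\big(L^2-L\cdot K+\tfrac12K^2-c_2(Y)\big)+\tfrac12N^2\\
&=1376+(2752-6912+8640-6144)+288=0 .
\end{align*}

Let $\mathcal F\neq0$ be a $\phi$-invariant subsheaf. Suppose its projection to $L$ is non-zero. At a general point, applying $\phi$ twice shows that $\mathcal F$ contains $N$, since $q\neq0$. Applying $\phi$ once then shows that it contains $P$. So $\mathcal F$ has rank four.

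Otherwise $\mathcal F\subset P\oplus N$. The bundle $P$ is semistable by Fact \ref{semistable}, and has degree $2L\cdot K-K^2=-3456$. The line bundle $N$ also has negative degree. Hence $\mathcal F$ has negative degree.
\end{proof}

Theorem \ref{simpson} now gives a metric on $E$ and a flat connection $D$. The connection preserves a volume form, and the Hermitian form $Q$ which is positive on $P$ and negative on $L$ and $N$. Its holonomy therefore lies in $\SU(2,2)$.

Give $T=\mathrm{Hom}(L,P)$ and $\mathcal A=\mathrm{Hom}(L,N)$ the induced metrics. At a point of $Y$, take unitary frames $\ell$ of $L$, $(e_1,e_2)$ of $P$ and $\nu$ of $N$. They determine unitary coordinates $v=(v_1,v_2)$ on $T$, in which $q$ is a symmetric matrix and
\begin{equation}\label{frames}
\begin{aligned}
\phi_v\ell&=v_1e_1+v_2e_2, &\phi_ve_k&=(qv)_k\,\nu,\\
\phi_v^*e_k&=\bar v_k\ell, &\phi_v^*\nu&=\overline{(qv)_1}\,e_1+\overline{(qv)_2}\,e_2 .
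\end{aligned}
\end{equation}
We write $|q|^2=\operatorname{tr}(q^*q)$.

\begin{prop}\label{bound}
Everywhere on $Y$ we have $|q|^2<2$, and hence $|\det q|<1$.
\end{prop}
\begin{proof}
Let $\mathcal R$ be the sum of $R_{v\bar v}$ over a unitary basis of $T$. By \eqref{hitchin} and \eqref{frames},
\[
\mathcal R_L=2,\qquad\mathcal R_P=q^*q-1,\qquad\mathcal R_N=-|q|^2 .
\]
Hence $\mathcal R_T=q^*q-3$ and $\mathcal R_{\mathcal A}=-|q|^2-2$.

Let $\square$ be the trace of $\partial\bar\partial$ for the metric on $T$. This is an elliptic operator with no term of order zero. Since $q$ is a holomorphic section of $T^*\otimes T^*\otimes\mathcal A$, Bochner's formula gives
\begin{align*}
\square|q|^2&=|\nabla q|^2-\langle\mathcal Rq,q\rangle\\
&\geq(|q|^2+2)|q|^2+2\operatorname{tr}\big((q^*q)^2\big)-6|q|^2\\
&\geq2|q|^2(|q|^2-2).
\end{align*}
The last step uses $2\operatorname{tr}((q^*q)^2)\geq|q|^4$ for $2\times2$ matrices.

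At a maximum point this gives $|q|^2\leq2$. So $f=|q|^2-2$ satisfies $f\leq0$ and $\square f-2|q|^2f\geq0$. By the strong maximum principle, either $f<0$ everywhere or $f\equiv0$. The second alternative fails because $q$ vanishes on $\mathcal E$. Finally, $|\det q|\leq|q|^2/2$.
\end{proof}

\subsection{The anti-de Sitter structure}
The form $Q$ induces a Hermitian form $Q_2$ on $\Lambda^2E$. Define an antilinear map $*$ on $\Lambda^2E$ by
\[
\alpha\wedge*\beta=Q_2(\alpha,\beta)\,\Omega,
\]
where $\Omega$ is a parallel unit section of $\det E$. Since $Q$ has signature $(2,2)$, the map $*$ is an involution. Its fixed bundle $W$ is flat and real of rank six.

The involution exchanges $L\wedge N$ with $\Lambda^2P$, and $L\wedge P$ with $P\wedge N$. So $W=W^+\oplus W^-$, where
\[
W^+=W\cap(L\wedge P\oplus P\wedge N),\qquad W^-=W\cap(L\wedge N\oplus\Lambda^2P).
\]
The form $-Q_2$ is positive definite on $W^+$, which has rank four, and negative definite on $W^-$, which has rank two. The holonomy of $W$ is thus a representation $\varrho:\pi_1(Y)\to\SO_0(4,2)$.

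Let $M\to Y$ be the unit circle bundle of $W^-$, and let $\widehat M$ be its pullback to the universal cover $\widetilde Y$. Trivializing the flat bundle $W$ over $\widetilde Y$ gives a $\varrho$-equivariant map
\[
\mathrm{dev}:\widehat M\to\AdS^5,\qquad(y,x)\mapsto x .
\]

\begin{prop}\label{dev}
The map $\mathrm{dev}$ is a diffeomorphism, and $\widetilde Y$ is contractible.
\end{prop}
\begin{proof}
Fix a point $(y,x)\in\widehat M$. The differential of $\mathrm{dev}$ maps the direction of the fibre onto $W^-\cap x^\perp$. The connection $\nabla$ preserves the splitting $W^+\oplus W^-$, while $\phi_v+\phi_v^*$ exchanges the summands. So for a tangent vector lying over $v\in T_y$, the $W^+$-component of its image is $(\phi_v+\phi_v^*)x$. We show that this is non-zero when $v\neq0$.

The two components of $x$ have equal norm, so we can choose the unitary frames with
\[
\sqrt2\,x=\ell\wedge\nu+e_1\wedge e_2 .
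\]
By \eqref{frames}, the component of $\sqrt2\,(\phi_v+\phi_v^*)x$ in $L\wedge P$ is
\[
\big(\overline{(qv)_1}-\bar v_2\big)\,\ell\wedge e_1+\big(\overline{(qv)_2}+\bar v_1\big)\,\ell\wedge e_2 .
\]
This vanishes exactly when $(q+J)v=0$, where $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Since $q$ is symmetric,
\[
\det(q+J)=\det q+1,
\]
which is non-zero by Proposition \ref{bound}. Hence $\mathrm{dev}$ is a local diffeomorphism.

Pulling back the metric makes the closed manifold $M$ Lorentzian, of constant curvature $-1$. Klingler \cite{Kl} proved that every closed Lorentzian manifold of constant curvature is geodesically complete. So $\widehat M$ is complete, and the local isometry $\mathrm{dev}$ is a covering map.

Each fibre of $\widehat M\to\widetilde Y$ maps diffeomorphically onto the unit circle of a negative definite plane. Such a circle is a deformation retract of $\AdS^5$. Thus $\mathrm{dev}$ is surjective on fundamental groups, and so it is a diffeomorphism.

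It follows that the inclusion of a fibre in $\widehat M$ is a homotopy equivalence. The homotopy sequence of the circle bundle then shows that $\widetilde Y$ is contractible.
\end{proof}

We now prove Theorem \ref{main}, in the following form.

\begin{thm}[Theorem \ref{main}]\label{main2}
The representation $\varrho$ is faithful, and $\Gamma=\varrho(\pi_1(Y))$ acts freely, properly discontinuously and cocompactly on $\AdS^5$ with quotient $M$. No finite index subgroup of $\Gamma$ is isomorphic to a cocompact lattice of $\U(2,1)$, and $\Gamma$ is Zariski dense in $\SO_0(4,2)$.
\end{thm}
\begin{proof}
The group $\pi_1(Y)$ acts on $\widehat M$ by deck transformations, with quotient $M$. Proposition \ref{dev} therefore gives the first assertion. It also shows that $Y$ is aspherical, so $\Gamma$ is torsion-free.

Suppose a finite index subgroup of $\Gamma$ is isomorphic to a cocompact lattice of $\U(2,1)$. That lattice is torsion-free and the center of $\U(2,1)$ is compact, so the lattice acts freely and cocompactly on the complex $2$-ball. Hence a finite cover of $Y$ is homotopy equivalent to a compact ball quotient.

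By Hirzebruch proportionality, the Euler characteristic of a compact ball quotient is three times the absolute value of its signature. Both numbers are homotopy invariants, and both are multiplicative in finite covers. But Lemma \ref{numbers} gives
\[
\chi(Y)=6144,\qquad 3\operatorname{sign}(Y)=K^2-2c_2(Y)=4992 .
\]
This is a contradiction.

In particular, $\Gamma$ is not standard. By Theorem \ref{criterion}, it is Zariski dense.
\end{proof}

Combining this with Fact \ref{KT} and Theorem \ref{criterion} gives the following.

\begin{cor}
The K\"ahler group $\pi_1(Y)$ is word hyperbolic, and $\varrho$ is a Zariski dense Anosov representation. Its image satisfies $\delta(\Gamma)<2$ and $\theta_{G/\Gamma}<\frac23$. Every standard uniformizing group of $\AdS^5$ has $\delta=2$ and $\theta=\frac23$.
\end{cor}

\begin{rem}
Part (b) of Theorem \ref{main} concerns only the abstract group. So neither $M$ nor any finite cover of $M$ can be deformed to a standard quotient. We do not know the exact value of $\delta(\Gamma)$, nor whether $L^2(G/\Gamma)$ is tempered. We also do not know whether every non-standard compact quotient of $\AdS^5$ comes from a variation of Hodge structure.
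\end{rem}

\begin{thebibliography}{GGKW}
\bibitem[AL]{AL} D. Alessandrini and Q. Li, \emph{AdS 3-manifolds and Higgs bundles}, Proc. Amer. Math. Soc. 146 (2018).
\bibitem[BBD]{BBD} T. Barbot, F. Bonsante, J. Danciger, W. Goldman, F. Gu\'eritaud, F. Kassel, K. Krasnov, J.-M. Schlenker and A. Zeghib, \emph{Some open questions on anti-de Sitter geometry}, arXiv:1205.6103.
\bibitem[Be]{Be} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).
\bibitem[BL]{BL} Y. Benoist and S. Liang, preprint; statements and numbering as quoted in \cite[\S3]{Sk}.
\bibitem[BHM]{BHM} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[BPS]{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).
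\bibitem[CTT]{CTT} B. Collier, N. Tholozan and J. Toulisse, \emph{The geometry of maximal representations of surface groups into $\SO_0(2,n)$}, Duke Math. J. 168 (2019).
\bibitem[Co]{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).
\bibitem[DK]{DK} S. Dey and M. Kapovich, \emph{Patterson--Sullivan theory for Anosov subgroups}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem[DL]{DL} A. J. Di Scala and T. Leistner, \emph{Connected subgroups of $\SO(2,n)$ acting irreducibly on $\mathbb R^{2,n}$}, Israel J. Math. 182 (2011).
\bibitem[Fi]{Fi} S. Filip, \emph{Uniformization of some weight 3 variations of Hodge structure, the Anosov property, and Lyapunov exponents}, arXiv:2110.07533.
\bibitem[Go]{Go} W. Goldman, \emph{Nonstandard Lorentz space forms}, J. Differential Geom. 21 (1985).
\bibitem[GGKW]{GGKW} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard, \emph{Anosov representations and proper actions}, Geom. Topol. 21 (2017).
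\bibitem[Hi]{Hi} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in Arithmetic and Geometry II, Birkh\"auser, 1983.
\bibitem[Is]{Is} T. Ishihara, \emph{Maximal spacelike submanifolds of a pseudoriemannian space of constant curvature}, Michigan Math. J. 35 (1988).
\bibitem[Ka]{Ka} F. Kassel, \emph{Deformation of proper actions on reductive homogeneous spaces}, Math. Ann. 353 (2012).
\bibitem[KMT]{KMT} F. Kassel, Y. Morita and N. Tholozan, \emph{Compact quotients of homogeneous spaces and homotopy theory of sphere bundles}, arXiv:2601.05857.
\bibitem[KT]{KT} F. Kassel and N. Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.
\bibitem[Kl]{Kl} B. Klingler, \emph{Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante}, Math. Ann. 306 (1996).
\bibitem[Ko]{Ko} S. Kobayashi, \emph{Differential Geometry of Complex Vector Bundles}, Princeton Univ. Press, 1987.
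\bibitem[Ku]{Ku} R. Kulkarni, \emph{Proper actions and pseudo-Riemannian space forms}, Adv. Math. 40 (1981).
\bibitem[LM]{LM} G.-S. Lee and L. Marquis, \emph{Anti-de Sitter strictly GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem[MST]{MST} D. Monclair, J.-M. Schlenker and N. Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, Geom. Topol. 30 (2026).
\bibitem[Sa]{Sa} F. Salein, \emph{Vari\'et\'es anti-de Sitter de dimension 3 exotiques}, Ann. Inst. Fourier 50 (2000).
\bibitem[SY]{SY} T. Sasaki and M. Yoshida, \emph{Linear differential equations in two variables of rank four I, II}, Math. Ann. 282 (1988).
\bibitem[Si]{Si} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
\bibitem[Sk]{Sk} A. Skenderi, \emph{Zariski density of discrete subgroups via critical exponents and unitary representations}, arXiv:2608.04966.
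\bibitem[Ul]{Ul} A. M. Uluda\u g, \emph{Covering relations between ball-quotient orbifolds}, Math. Ann. 328 (2004).
\bibitem[Ze]{Ze} A. Zeghib, \emph{On closed anti de Sitter spacetimes}, Math. Ann. 310 (1998).
\bibitem[Zh]{Zh} F. Zheng, \emph{Hirzebruch--Kato surfaces, Deligne--Mostow's construction, and new examples of negatively curved compact K\"ahler surfaces}, Comm. Anal. Geom. 7 (1999).
\end{thebibliography}
\end{document}
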